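\documentclass{amsart}
\usepackage[hmargin=3cm,top=3cm,bottom=3cm,includehead]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fc}{\mathfrak c}
\newcommand{\one}{\mathbf 1}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Sharp rates of convergence for the Landau equation]
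{Sharp rates of convergence to equilibrium for the homogeneous Landau equation with soft and Coulomb potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spatially homogeneous Landau equation for all $\gamma\in[-3,0)$. We prove that every weak solution with finite mass, energy and entropy converges to the Maxwellian, and we bound the distance at time $t$ from above and from below in terms of the initial energy beyond the radius $(2|\gamma|t)^{1/|\gamma|}$. This gives the optimal rate for polynomial and stretched exponential tails. For $\gamma\in(-2,0)$ it gives exponential convergence at the rate of the spectral gap, with the sharp threshold on the tail. For $\gamma\le-2$ and Gaussian tails it gives the rate $\exp(-ct^{2/|\gamma|})$, whose exponent is optimal. For power-like tails we also find the leading term of the solution.
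\end{abstract}

\maketitle

\section{Introduction}

Collisions in a spatially uniform plasma are described by the Landau equation
\begin{equation}\label{eq:landau}
\partial_t f=Q(f,f),\qquad f_{|t=0}=f_0,
\end{equation}
for a density $f=f(t,v)\ge0$ on $\R_+\times\R^3$. Here
\[
Q(g,f)=\nabla\cdot\{(a*g)\nabla f-(b*g)f\}=(a*g):\nabla^2f-(\fc*g)f,
\]
\[
a(z)=|z|^{\gamma+2}\Pi(z),\qquad b(z)=\nabla\cdot a(z)=-2|z|^\gamma z,\qquad \fc=\nabla\cdot b,
\]
and $\Pi(z)$ is the orthogonal projection onto $z^\perp$. We treat the whole range of soft potentials $\gamma\in[-3,0)$. One has $\fc=-2(\gamma+3)|z|^\gamma$, except in the Coulomb case $\gamma=-3$, where $\fc=-8\pi\delta_{z=0}$.

Write $z=v-v_*$ and $g_*=g(v_*)$. The operator acts on test functions by
\[
\la Q(f,f),\varphi\ra=\frac12\iint ff_*\,\cK\varphi,\qquad
\cK\varphi=a(z):(\nabla^2\varphi+\nabla^2\varphi_*)+2b(z)\cdot(\nabla\varphi-\nabla\varphi_*).
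\]
Since $\cK$ annihilates $1,v,|v|^2$, mass, momentum and energy are conserved, and we normalise
\begin{equation}\label{eq:norm}
\int f_0=1,\qquad\int vf_0=0,\qquad\int|v|^2f_0=3 .
\end{equation}
The entropy $H(f)=\int f\log f$ is dissipated at the rate
\[
D(f)=2\iint|z|^{\gamma+2}\big|\Pi(z)(\nabla-\nabla_*)\sqrt{ff_*}\big|^2 ,
\]
and the equilibrium selected by \eqref{eq:norm} is $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$.

The linearised operator is $\cL h=Q(\mu,h)+Q(h,\mu)$. Its dual $\cL^*\psi=\int\mu_*\cK\psi\,dv_*$ is symmetric in $L^2(\mu\,dv)$, with Dirichlet form
\[
\cD(\psi)=-\int\psi\,\cL^*\psi\,\mu=\frac12\iint\mu\mu_*\,a(z)(\nabla\psi-\nabla\psi_*)\cdot(\nabla\psi-\nabla\psi_*).
\]
Let $\pi$ be the orthogonal projection of $L^2(\mu\,dv)$ onto the span of $1,v_1,v_2,v_3,|v|^2$.

\begin{prop}[\cite{DL,Guo,MS}]\label{prop:gap}
For $\gamma\in[-3,0)$ there is $\delta_0>0$ such that $\cD(\psi)\ge\delta_0\int\jv^{\gamma+2}\psi^2\mu$ whenever $\pi\psi=0$. In particular, for $\gamma\ge-2$ the spectral gap $\lambda_0=\inf\{\cD(\psi):\pi\psi=0,\ \int\psi^2\mu=1\}$ is positive.
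\end{prop}

\subsection{Existing results}
Toscani and Villani \cite{TV} proved algebraic convergence for mollified soft potentials. For the true kernel, Carrapatoso \cite{C} obtained algebraic convergence when $\gamma\in(-2,0)$ and $f_0$ has sufficiently many moments. His main theorem is the bound $\|f(t)-\mu\|_{L^1}\le Ce^{-\lambda_0t}$ for $\gamma\in(-1,0)$ and $f_0\in L^1(e^{\kappa\jv^s})$ with $|\gamma|<s<2+\gamma$.

In the Coulomb case, Carrapatoso, Desvillettes and He \cite{CDH} treated all weak solutions. For $f_0\in L^1_\ell$ with $\ell>19/2$, they showed that the relative entropy is $O(t^{-b})$ for $b<(2\ell^2-25\ell+57)/(9(\ell-2))$. They also obtained a stretched exponential rate, with exponent at most $1/7$. For $\gamma\in[-3,-2)$, Carrapatoso and Mischler \cite[Corollary 1.3]{CM} constructed a solution converging in $L^2$ like $\exp(-ct^{s/|\gamma|})$ when $f_0\in L^1(e^{\kappa\jv^s})$ with $s<1/2$. Near equilibrium, the rate $\exp(-ct^{s/|\gamma|})$ is known for all $s\le2$ \cite{SG,CM}. Global smooth solutions for large data were found by Guillen and Silvestre \cite{GS}, and then for rougher data with extra moments in \cite{DGGL,Ji}. We do not use these regularity results.

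For the Boltzmann equation with soft potentials, Carlen, Carvalho and Lu \cite{CCL} identified the energy tail of $f_0$ as an obstruction to fast convergence and derived lower bounds from it. Our lower bounds are in that spirit. Li \cite{Li} recently obtained the optimal stretched exponent for the cut-off Boltzmann equation with $-3<\gamma\le-2$ and large smooth data with Gaussian decay. As reported there, Villani \cite[Guess 24.1]{V25} predicted the exponent for rapidly decaying data and any angular singularity. In the Landau limit his formula gives $\min(1,2/|\gamma|)$.

We know of no earlier matching upper and lower bounds for \eqref{eq:landau} with soft potentials, and of no convergence result in the Coulomb case that assumes only finite energy and entropy.

\subsection{Main results and strategy}

\begin{definition}\label{def:weak}
Let $f_0\ge0$ satisfy \eqref{eq:norm} and $H(f_0)<\infty$. A \emph{weak solution} is a nonnegative $f\in C([0,\infty);\cD')$ with $f(0)=f_0$ such that, for all $t\geq0$, $f(t)$ is a function satisfying \eqref{eq:norm},
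\[
H(f(t))+\int_0^tD(f(s))\,ds\le H(f_0),
\]
and, for all $\varphi\in C^1([0,\infty);C_c^\infty)$,
\begin{equation}\label{eq:weak}
\int f(t)\varphi(t)-\int f_0\varphi(0)=\int_0^t\Big\{\int f\partial_s\varphi+\la Q(f,f),\varphi\ra\Big\}ds .
\end{equation}
\end{definition}

Such solutions exist for every such $f_0$. For $\gamma<-2$ they are the $H$-solutions of Villani \cite{V98}, by a theorem of Desvillettes \cite{D}. Uniqueness plays no role below.

Put
\[
\sigma=|\gamma|,\qquad q=\min(\sigma,2),\qquad\beta=q/\sigma,\qquad\Theta_\lambda(t)=\exp(-\lambda\,t_+^\beta)\quad(t\in\R).
\]
A fast particle obeys, to leading order, the classical slowing-down law $\frac{d}{dt}|v|=-2|v|^{1-\sigma}$. We define its slowing-down time, and the initial energy of the particles that are still fast at time $t$, by
\[
\tau(v)=\frac{|v|^\sigma}{2\sigma},\qquad\cT(t)=\int_{\tau(v)>t}|v|^2f_0 .
\]

\begin{thm}[Two-sided bound]\label{thm:main}
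Let $\gamma\in[-3,0)$, $\bar H\in\R$ and $\eps\in(0,1]$. There are $C,c,\lambda>0$ depending only on $\gamma,\bar H,\eps$, with $\lambda=\lambda_0$ if $\gamma>-2$, such that every weak solution with $H(f_0)\le\bar H$ satisfies, for all $t\ge0$,
\begin{equation}\label{eq:main}
c\,\cT((1+\eps)t)-Ce^{-ct^{2/\sigma}}\le\|f(t)-\mu\|_{L^1_2}\le C\int\jv^2f_0(v)\,\Theta_\lambda\big(t-(1+\eps)\tau(v)\big)\,dv .
\end{equation}
\end{thm}

For $s>0$ let $\kappa_s=\sup\{\kappa\ge0:\int e^{\kappa|v|^s}f_0<\infty\}\in[0,\infty]$.

\begin{cor}[Optimal rates]\label{cor:rates}
Let $\gamma\in[-3,0)$, let $f$ be a weak solution and let $u(t)=\|f(t)-\mu\|_{L^1_2}$.
\begin{enumerate}[(i)]
\item $u(t)\to0$ as $t\to\infty$. For suitable $f_0$ the convergence is arbitrarily slow.
\item For $\ell>2$, one has $u(t)=O(t^{-(\ell-2)/\sigma})$ if and only if $\int_{|v|>R}|v|^2f_0=O(R^{2-\ell})$. This holds in particular if $f_0\in L^1_\ell$.
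\item For $0<s<q$, one has $\liminf_{t\to\infty}(2\sigma t)^{-s/\sigma}\log(1/u(t))=\kappa_s$.
\item Let $\gamma\in(-2,0)$. If $2\sigma\kappa_\sigma>\lambda_0$, then $u(t)\le Ce^{-\lambda_0t}$. Otherwise $\liminf_{t\to\infty}t^{-1}\log(1/u(t))=2\sigma\kappa_\sigma$.
\item Let $\gamma\in[-3,-2]$. Then $u(t)=O(e^{-ct^{2/\sigma}})$ for some $c>0$ if and only if $\kappa_2>0$. If $f_0$ has compact support, then also $\|f(t)-\mu\|_{L^1}\ge e^{-Ct^{2/\sigma}}$ for large $t$.
\end{enumerate}
\end{cor}

A moment $L^1(e^{\kappa\jv^s})$ with $s>|\gamma|$ gives $\kappa_\sigma=\infty$. Hence (iv) contains the main theorem of \cite{C}, extends it to $\gamma\in(-2,0)$, and locates the threshold on the tail.

For tails that decay like a power, or more slowly, we identify the leading term. It involves the energy that the slowing-down law leaves in the tail at time $t$,
\[
\cE(t)=\int\big(|v|^\sigma-2\sigma t\big)_+^{2/\sigma}f_0(v)\,dv .
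\]

\begin{thm}[Asymptotic profile]\label{thm:profile}
Let $\gamma\in[-3,0)$ and assume that $0<\cT(t)\le C_0\cT(2t)$ for some $C_0$ and all $t\geq0$. Then every weak solution satisfies
\[
\Big\|f(t)-\mu+\cE(t)\,\frac{|v|^2-3}{6}\,\mu\Big\|_{L^1}=o(\cE(t))\qquad(t\to\infty).
\]
In particular $\|f(t)-\mu\|_{L^1}\sim\sqrt{6/(\pi e^3)}\;\cE(t)$.
\end{thm}

For example, if $\gamma=-3$ and $f_0\sim A|v|^{-n}$ at infinity with $n>5$, then $\cE(t)\sim\frac{4\pi A}{3}B(\frac53,\frac{n-5}{3})(6t)^{-(n-5)/3}$, where $B$ is Euler's beta function.

\begin{rem}
For $\gamma\le-2$ and Gaussian tails we obtain the optimal power $t^{2/\sigma}$, but we do not determine the best constant in front of it. In particular we do not reach the rate $\lambda_0$ at $\gamma=-2$. Our statements concern $L^1$ norms, not the relative entropy.
\end{rem}

As in \cite{Mo,C,CM}, an entropy argument brings the solution near $\mu$, and the linearised operator then takes over. Here this scheme has to work without higher moments and without smoothness. It rests on three ingredients.
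\begin{enumerate}[(1)]
\item Pointwise bounds for the semigroup of $\cL^*$ (Section~\ref{sec:lin}).
\item Upper and lower tail estimates along the slowing-down trajectories (Section~\ref{ssec:tail}). Collisions with small relative velocity are controlled by the entropy dissipation, as in \cite{V98}.
\item A renormalised inequality valid for every weak solution (Section~\ref{ssec:reg}), which turns weak estimates into $L^1$ estimates.
\end{enumerate}
In Section~\ref{sec:conv} we test the equation against the dual solution, cut off at a slowly growing radius.

\subsection{Notations}
We write $r=|v|$, $\jv=(1+r^2)^{1/2}$, $\|g\|_{L^1_k}=\int\jv^k|g|$ and $\tau(R)=R^\sigma/(2\sigma)$. We fix a smooth radial $\chi$ with $\one_{B_1}\le\chi\le\one_{B_2}$ and put $\chi_R=\chi(\cdot/R)$. Primes on radial functions denote derivatives in $r$. We set
\[
\cG_g\varphi=(a*g):\nabla^2\varphi+2(b*g)\cdot\nabla\varphi,\qquad\cG=\cG_\mu,
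\]
\[
h=f-\mu,\qquad u(t)=\|h(t)\|_{L^1_2},\qquad E_p(t,R)=\int_{r>R}r^pf(t),\qquad\cT_p(t)=\int_{\tau(v)>t}r^pf_0 .
\]
Since $\int\jv^2h=0$ and $h_-\le\mu$,
\begin{equation}\label{eq:neg}
u=2\int\jv^2h_-\le C\|h\|_{L^1}\log(4/\|h\|_{L^1}).
\end{equation}
Thus $u$ and $\|h\|_{L^1}$ differ at most by a logarithm. We often use $\Theta_\lambda(x+y)\ge\Theta_\lambda(x)\Theta_\lambda(y)$ for $x,y\in\R$. Constants may depend on $\gamma$, $\bar H$ and on the parameters fixed in each statement.

\section{The linearised operator}\label{sec:lin}

Integration by parts gives $\cL^*=\cG+\cN$, where $\cN\psi=\sum_{ij}a_{ij}*(\psi\,\partial_{ij}\mu)-\fc*(\psi\mu)$. Hence
\begin{equation}\label{eq:N}
|\cN\psi|\le C\jv^{2-\sigma}\sup\mu^{1/2}|\psi|,\qquad|\nabla\cN\psi|\le C\jv^{2-\sigma}\sup\mu^{1/2}(|\psi|+|\nabla\psi|).
\end{equation}
We recall the following facts (\cite{DL,Guo}; see \cite[Lemma 2.1]{CM} and \cite[Lemma 2.3]{CTW}). The matrix $\bar a=a*\mu$ is smooth and positive definite. It has the eigenvalue $\ell_1$ in the direction $v$ and the eigenvalue $\ell_2$ on $v^\perp$, and $\bar b=b*\mu=-\ell_1v$. As $r\to\infty$,
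\begin{equation}\label{eq:ell}
\ell_1\sim2r^{-\sigma},\quad\ell_2\sim r^{2-\sigma},\quad\partial^\alpha\ell_1=O(r^{-\sigma-|\alpha|}),\quad\partial^\alpha\ell_2=O(r^{2-\sigma-|\alpha|}).
\end{equation}
For radial $\phi$ it follows that
\begin{equation}\label{eq:Grad}
\cG\phi=\ell_1\phi''+2(\ell_2/r-r\ell_1)\phi'=(2+o(1))\,r^{-\sigma}\phi''-(2+o(1))\,r^{1-\sigma}\phi' .
\end{equation}

\subsection{A supersolution}
Let $K=1+4/q$ and
\[
m_\lambda(t,v)=\exp\big(K\lambda\jv^q-\lambda(t+\jv^\sigma)^\beta\big),\qquad t\ge0 .
\]
Then
\begin{equation}\label{eq:m}
e^{(K-1)\lambda\jv^q}\Theta_\lambda(t)\le m_\lambda\le e^{K\lambda\jv^q}\Theta_\lambda(t).
\end{equation}

\begin{lem}\label{lem:super}
Let $\lambda>0$, with $\lambda\le1/100$ if $\sigma\ge2$. There is $R_1$ such that $(\partial_t-\cG)m_\lambda\ge\lambda\jv^{q-\sigma}m_\lambda$ for $r\ge R_1$ and $t\geq0$. Moreover $|\partial_tm_\lambda|+\sum_{j\le2}|\nabla^jm_\lambda|\le Ce^{r^2/20}\Theta_\lambda(t)$.
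\end{lem}

\begin{proof}
Let $F=\log m_\lambda$. Then $F'=q\lambda(K-\vartheta)r\jv^{q-2}$ with $\vartheta=(\jv^\sigma/(t+\jv^\sigma))^{1-\beta}\in(0,1]$. Also $|F''|\le C\jv^{q-2}$ and $0\geq\partial_tF\ge-\lambda\jv^{q-\sigma}$. For large $r$, uniformly in $t$, we have $4\lambda r\jv^{q-2}\le F'\le r/10$. So \eqref{eq:Grad} gives
\[
\cG m_\lambda/m_\lambda\le-r^{1-\sigma}F'\le-2\lambda\jv^{q-\sigma}.
\]
The last assertion follows from \eqref{eq:m}, because either $q<2$ or $K\lambda\le3/100$.
\end{proof}

\subsection{Pointwise decay of the dual semigroup}
Let $\mathcal S_\varrho$ be the set of $\psi_0\in C^4_c(B_\varrho)$ with $\|\psi_0\|_{C^4}\le1$.

\begin{prop}\label{prop:dual}
There are $\lambda_1,L>0$ depending only on $\gamma$, with $\lambda_1=\lambda_0$ if $\sigma<2$, such that the following holds. For $\psi_0\in\mathcal S_\varrho$, the problem $\partial_t\psi=\cL^*\psi$, $\psi(0)=\psi_0-\pi\psi_0$, has a classical solution satisfying
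\[
|\nabla^j\psi|\le C_\varrho\jv^{2+j}\,\Theta_{\lambda_1}(t-L\jv^\sigma)\quad(j=0,1,2),\qquad|\psi|\le C_\varrho\,e^{r^2/5}\,\Theta_{\lambda_1}(t).
\]
\end{prop}

\begin{proof}
Take $\lambda=\lambda_0$ if $\sigma<2$, and $\lambda=\min(\delta_0/2,1/100)$ otherwise. Write $\Theta=\Theta_\lambda$.

\smallskip\noindent\textit{Step 1. Construction.}
Since $\cG\jv^n\le C_n\jv^n$, the diffusion generated by $\cG$ does not explode. Its semigroup acts on the continuous functions with $\sup|\psi|/\jv^2<\infty$, and $\cN$ is bounded on this space. Picard iteration in Duhamel's formula gives a continuous solution of $\partial_t\psi-\cG\psi=\cN\psi$ that is bounded in this space locally in time. It is classical by the local estimates used in Step 3. Fix $T$ and let
\[
M=1+\sup_{t\le T}\ \Theta(t)^{-1}\sup_v\mu^{1/2}|\psi(t)|<\infty .
\]
Below $t\le T$, and constants do not depend on $T$.

\smallskip\noindent\textit{Step 2. Comparison.}
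We have $|\psi|\le CM\Theta$ on $B_{R_1}$, and $|\cN\psi|\le CM\jv^{2-\sigma}\Theta$ everywhere. Enlarge $R_1$ if necessary. By \eqref{eq:Grad}, \eqref{eq:m} and Lemma~\ref{lem:super}, both $W=\jv^2$ and $W=m_\lambda$ satisfy
\[
(\partial_t-\cG)W\ge c\jv^{2-\sigma}\Theta\quad\text{for }r\ge R_1,\qquad W\ge\Theta,\qquad W(0)\ge c\jv^2 .
\]
Apply the maximum principle outside $B_{R_1}$, adding a vanishing multiple of $e^{Ct}\jv^4$ to control infinity. This yields
\begin{equation}\label{eq:psi0}
|\psi|\le CM\min(\jv^2,m_\lambda).
\end{equation}

\smallskip\noindent\textit{Step 3. Derivatives.}
We use an anisotropic rescaling of the kind introduced in \cite{CSS}. Given $(t_0,v_0)$, let $\rho=\la v_0\ra$. Let $A$ multiply the direction of $v_0$ by $1/\rho$ and fix $v_0^\perp$. Set
\[
\tilde\psi(s,y)=\psi(t_0+\rho^{\sigma-2}s,\ v_0+Ay),\qquad-1<s\le0,\quad|y|<1 .
\]
The equation for $\tilde\psi$ has diffusion matrix $\rho^{\sigma-2}A^{-1}\bar aA^{-1}$, drift $2\rho^{\sigma-2}A^{-1}\bar b$ and source $\rho^{\sigma-2}\cN\psi$.

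For large $\rho$, let $e=v_0/|v_0|$ and $v=v_0+Ay$. Then $\Pi(v)e$ and $\rho^{-1}A^{-1}v/|v|-e$ are $O(1/\rho)$, together with their $y$-derivatives. By \eqref{eq:ell}, the rescaled coefficients are therefore bounded in $C^2_y$ and uniformly elliptic, uniformly in $v_0$.

Let $K'=4K+1$ and $P(t,\rho)=\min(1,e^{\lambda(K'\rho^q-t^\beta)})$. On the cylinder, $\jv\le2\rho$ and $t^\beta\ge t_0^\beta-\rho^q$. So \eqref{eq:psi0} and \eqref{eq:N} bound $\tilde\psi$ and the source by $CM\rho^2P(t_0,\rho)$. The interior $W^{2,1}_p$ estimate with $p>5$ \cite[Chapter VII]{Lie} gives the same bound for $\nabla_y\tilde\psi$ in a smaller cylinder. If the cylinder reaches $t=0$, we use the estimate up to the initial time. In that case $P=1$, and the rescaled datum is $O(\rho^2)$ in $C^4$.

Thus $|\nabla\psi|\le CM\jv^3P(t,\jv)$. Since either $q<2$ or $K'\lambda\le13/100$,
\begin{equation}\label{eq:psi1}
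|\psi|+|\nabla\psi|\le CMe^{r^2/5}\Theta(t).
\end{equation}
Now \eqref{eq:N} bounds the $y$-gradient of the source by $CMP(t_0,\rho)$. The same interior estimate for the differentiated equation bounds $\nabla_y^2\tilde\psi$. Altogether
\begin{equation}\label{eq:psi2}
|\nabla^j\psi|\le CM\jv^{2+j}P(t,\jv),\qquad j=0,1,2 .
\end{equation}

\smallskip\noindent\textit{Step 4. Bound on $M$.}
Let $\|\cdot\|$ be the norm of $L^2(\mu\,dv)$. The bounds \eqref{eq:psi2} justify $\pi\psi(t)=0$ and $\frac{d}{dt}\|\psi\|^2=-2\cD(\psi)$. If $\sigma<2$, then $\|\psi(t)\|\le C\Theta(t)$. If $\sigma\ge2$, Proposition~\ref{prop:gap} and \eqref{eq:psi0} give, for any $R\ge1$,
\[
\frac{d}{dt}\|\psi\|^2\le-2\delta_0R^{2-\sigma}\big(\|\psi\|^2-CM^2e^{-R^2/4}\big).
\]
Integrate on $[0,t]$ with $R=\max(1,t^{1/\sigma})$. We get $\|\psi(t)\|\le CM\Theta(t)^2$, and also $\|\psi(t)\|\le C$. In all cases, therefore, $\|\psi(t)\|\le CM^{1/2}\Theta(t)$.

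For each $\eta>0$, interpolation on a large ball gives
\[
\sup\mu^{1/2}|\psi|\le\eta\sup e^{-r^2/5}(|\psi|+|\nabla\psi|)+C_\eta\|\psi\| .
\]
With \eqref{eq:psi1} we find $M\le1+C\eta M+C_\eta M^{1/2}$. Hence $M\le C$.

Finally take $L=(4K')^{1/\beta}$, with $\lambda_1=\lambda$ if $\sigma<2$ and $\lambda_1=3\lambda/4$ otherwise. Then $P(t,\rho)\le\Theta_{\lambda_1}(t-L\rho^\sigma)$.
\end{proof}

\section{A priori estimates}

From now on $f$ is a weak solution with $H(f_0)\le\bar H$, and $D=D(f(t))$. We have $\int_0^\infty D\,dt\le\bar H-H(\mu)$. Estimates involving $D$ are stated at times when it is finite.

\subsection{Preliminaries}
We use two known facts. The first is the entropy dissipation estimate of Desvillettes \cite[Theorems 1 and 3]{D}:
\begin{equation}\label{eq:fisher}
\int\jv^{-3}\,i\le C(1+D),\qquad\text{where }i=4|\nabla\sqrt f|^2 .
\end{equation}
The second is local ellipticity \cite{DV1,ALL,Si}: on each ball $B_\varrho$,
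\begin{equation}\label{eq:coer}
a*f\ge c_\varrho\,\mathrm{Id}.
\end{equation}
By the Sobolev and Hardy inequalities, \eqref{eq:fisher} implies
\begin{equation}\label{eq:hardy}
\|f\|_{L^3(B_\varrho)}\le C_\varrho(1+D),\qquad\int_{|z|\le1}|z|^{-2}f_*\,dv_*\le C\jv^3(1+D).
\end{equation}
In particular $|z|^{1-\sigma}*f\le C\jv^3(1+D)$. If $|g|\le f+\mu$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:abound}
|z|^{2-\sigma}*|g|\le C\jv^2(1+D)^{1/2}\|g\|_{L^1_2}^{1/2}.
\end{equation}
Since $|\cK\varphi|\le C|z|^{2-\sigma}\sup_{[v,v_*]}|\nabla^2\varphi|$, we deduce
\begin{equation}\label{eq:quad}
\iint|g||g_*||\cK\varphi|\le C\|\nabla^2\varphi\|_\infty(1+D)^{1/2}\|g\|_{L^1_2}^{3/2}.
\end{equation}
By truncation and mollification, \eqref{eq:weak} therefore extends to all $\varphi\in C^1_t\cap C^2_v$ such that $\nabla^2\varphi$ and $\jv^{-2}\partial_t\varphi$ are bounded on bounded time intervals.

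Let $w=(|v|^2+|v_*|^2)^{1/2}$.

\begin{lem}\label{lem:diss}
Let $\zeta$ be a lower semicontinuous function of $(|z|,w)$ with values in $[0,1]$, and let $\varphi\in C^2$ have bounded Hessian. Then
\[
\Big|\iint\zeta ff_*\cK\varphi\Big|\le CD^{1/2}\Big(\iint\zeta ff_*|z|^{4-\sigma}\sup_{[v,v_*]}|\nabla^2\varphi|^2\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:quad} and monotone approximation, we may assume that $\zeta$ is smooth with compact support in $\{z\ne0\}$. We have $\cK\varphi=(\nabla-\nabla_*)\cdot\{a(z)(\nabla\varphi-\nabla\varphi_*)\}$ and $\Pi(z)(\nabla-\nabla_*)\zeta=0$. So the integral equals
\[
-2\iint\zeta\sqrt{ff_*}\ a(z)(\nabla-\nabla_*)\sqrt{ff_*}\cdot(\nabla\varphi-\nabla\varphi_*),
\]
and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{Tail estimates}\label{ssec:tail}
The next lemma compares the collision operator with the slowing-down law. For $0<\delta\le\theta\le1/10$ let
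\[
N=\{|z|<\theta w\},\qquad N_1=\{|z|<\delta\min(1,w)\}\subset N .
\]
On $N$, the moduli of any two points of the segment $[v,v_*]$ have ratio at most $e^{2\theta}$. On $N_1$ the ratio is at most $e^{2\delta}$.

\begin{lem}\label{lem:radial}
Let $\phi\in C^2$ be radial, with $|\nabla^2\phi|\le C\min(1,r^4)$. Let $\Lambda=\sup_{[v,v_*]}|\nabla^2\phi|$. Then
\begin{multline*}
\Big|\la Q(f,f),\phi\ra+2\int fr^{1-\sigma}\phi'\Big|\le C_\theta\int fr^{-\sigma}(|\phi'|+|\nabla^2\phi|)\\
+CD^{1/2}\Big(\delta\iint_{N_1}ff_*\Lambda^2\Big)^{1/2}+\frac C\delta\iint_Nff_*(r^{-1}+r^{3-\sigma})\Lambda .
\end{multline*}
\end{lem}

\begin{proof}
On $N_1$ apply Lemma~\ref{lem:diss}, noting that $|z|^{4-\sigma}\le\delta$. On $N\setminus N_1$ use $|z|^{2-\sigma}\le C\delta^{-1}(r^{-1}+r^{3-\sigma})$. By symmetry, the complement of $N$ contributes
\[
\iint_{N^c}ff_*|z|^{-\sigma}\Big\{-2(r^2-|v_*|^2)\frac{\phi'}r+\frac{|v\times v_*|^2}{r^2}\Big(\phi''-\frac{\phi'}r\Big)\Big\}.
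\]
There $|z|\ge\theta r$, so the terms containing $|v_*|^2$ or $|v\times v_*|^2$ are bounded by $C_\theta\int fr^{-\sigma}|\nabla^2\phi|$.

If $|v_*|\le r/2$, then $(v,v_*)\in N^c$ and $\big||z|^{-\sigma}-r^{-\sigma}\big|\le Cr^{-\sigma-1}|v_*|$. The set $|v_*|>r/2$ has mass at most $C/r$. Hence $\int\one_{N^c}f_*|z|^{-\sigma}dv_*=r^{-\sigma}+O_\theta(r^{-\sigma-1})$, which proves the lemma.
\end{proof}

For $p\in[3/2,2]$, $k\ge10$ and $\varrho\ge1$ we use the weight
\begin{equation}\label{eq:phi}
\phi=r^p\omega,\qquad\omega=\frac{y^k}{1+y^k},\qquad y=\frac r\varrho .
\end{equation}
It satisfies
\begin{equation}\label{eq:phider}
r\phi'=(p+k(1-\omega))\phi,\qquad|\nabla^2\phi|\le Ck\phi'/r\le Ck^2\phi/r^2 .
\end{equation}
We call $\{y\le e^{-\theta}\}$ the \emph{low region}. There $\omega\le Ce^{-\theta k}y^6$, so
\begin{equation}\label{eq:low}
\int_{y\le e^{-\theta}}f\phi\,r^{-j}\le Ce^{-\theta k}\varrho^{-j},\qquad0\le j\le5 .
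\end{equation}

\begin{lem}\label{lem:logistic}
Fix $\theta\in(0,1/10]$. Let $Y=\int f\phi$ and $Z=\int fr^{1-\sigma}\phi'$. Then, with $C$ independent of $k$ and $\varrho$,
\[
|\la Q(f,f),\phi\ra+2Z|\le C\Big(\frac1\varrho+\frac k{\varrho^2}\Big)Z+C\alpha\,(Y+e^{-\theta k/2}),
\]
where $\alpha=D+\big(1+k^6E_p(t,e^{-3\theta}\varrho)\big)\varrho^{-\sigma-1/2}$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:radial} with $\delta=\theta k^{-4}$. By \eqref{eq:phider} and \eqref{eq:low}, its first term is at most
\[
C(\varrho^{-1}+k\varrho^{-2})Z+Ck^2e^{-\theta k}\varrho^{-\sigma-1}.
\]

Let $g=\phi/r^2$, so that $|rg'|\le kg$. On $N_1$ the values of $g$ along $[v,v_*]$ are comparable, whence $\delta\Lambda^2\le Cgg_*$. The second term is thus at most $CD^{1/2}\int fg\le CD^{1/2}\varrho^{-2}(Y+e^{-\theta k})$. Moreover $D^{1/2}\varrho^{-2}\le D+\varrho^{-4}\le\alpha$.

On $N$ we have $\Lambda\le Ck^2(g+g_*)$, because $\omega$ is increasing. By symmetry the third term is at most
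\[
Ck^6\int f\phi\,(r^{-3}+r^{1-\sigma})\Big(\int\one_Nf_*\,dv_*\Big)dv .
\]
In the low region, bound the inner integral by $Cr^{-2}$ and use \eqref{eq:low}. This gives $Ck^6e^{-\theta k}\varrho^{-\sigma-1}$. Elsewhere, bound it by $Cr^{-p}E_p(t,e^{-3\theta}\varrho)$. This gives $Ck^6E_p(t,e^{-3\theta}\varrho)\varrho^{1-p-\sigma}Y$, and $1-p\le-1/2$.
\end{proof}

\begin{prop}\label{prop:tail}
For $\eps\in(0,1]$ there are $C,c>0$ such that, for $t\ge0$ and $R>0$,
\begin{align}
E_p(t,R)&\le C\,\cT_p\Big(\frac{t+\tau(R)}{1+\eps}\Big)+Ce^{-cR^2}&&\text{for }p\in\{3/2,2\},\label{eq:tailup}\\
\cT\big((1+\eps)(t+\tau(R))\big)&\le CE_2(t,R)+Ce^{-cR^2}&&\text{if }\tau(R)\ge\eps t .\label{eq:taillow}
\end{align}
\end{prop}

\begin{proof}
We may assume that $R$ is large, since otherwise both bounds are trivial. Choose $\theta\le1/10$ with $e^{5\theta\sigma}\le1+\eps$. For $s\in[0,t]$ and integers $|j|\le5$, put
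\[
X_s=(R^\sigma+2\sigma(t-s))^{1/\sigma},\qquad e_j(s)=E_p(s,e^{j\theta}X_s).
\]
Note that $\int_0^tX_s^{-\sigma-1/2}ds\le R^{-1/2}$.

Use \eqref{eq:phi} with $\varrho=e^{j\theta}X_s$ and $k_0\le k\le c_0R^2$. Here $k_0$ is large and $c_0$ is small, depending on $\theta$. With $\nu=e^{j\theta\sigma}$ we have
\[
\partial_s\phi=2\nu y^\sigma k(1-\omega)\,r^{-\sigma}\phi,\qquad\tfrac12e_j\le Y\le e_{j-1}+3e^{-\theta k}.
\]
Moreover $\int_0^t\alpha\,ds\le C$ provided that
\begin{equation}\label{eq:cond}
k^6\sup_se_{j-3}(s)\le CR^{1/2}.
\end{equation}

\smallskip\noindent\textit{Step 1. Slow barriers, $j\le-1$.}
We claim that $\partial_s\phi\le2\sqrt\nu\,r^{1-\sigma}\phi'$. This is clear from \eqref{eq:phider} if $y^\sigma\le\nu^{-1/2}$. Otherwise $y\ge e^{\theta/2}$, and $y^\sigma k(1-\omega)\le ky^{\sigma-k}\le1$ for $k\geq k_0$, which gives the claim again.

Since $\nu<1$, the first error term in Lemma~\ref{lem:logistic} is absorbed when $R$ is large and $c_0$ is small. So $\dot Y\le C\alpha(Y+e^{-\theta k/2})$. Under \eqref{eq:cond}, Gronwall's lemma gives
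\begin{equation}\label{eq:slow}
\sup_se_j(s)\le C\big(e_{j-1}(0)+e^{-\theta k/2}\big).
\end{equation}

First take $j=-4$ and $k=R^{1/12}$. Then \eqref{eq:cond} holds because $E_p\le3$, and we obtain
\[
\sup_se_{-4}(s)\le Ce_{-5}(0)+Ce^{-cR^{1/12}}.
\]
Next take $j=-1$ and
\begin{equation}\label{eq:k}
k=\min\big(c_0R^2,\ k_0+2\theta^{-1}\log(3/E)\big),\qquad E=e_{-5}(0).
\end{equation}
The first bound shows that $k^6\sup_se_{-4}\le C$, so \eqref{eq:cond} holds again. Also $e^{-\theta k/2}\le E+e^{-cR^2}$. Hence $e_0(t)\le e_{-1}(t)\le Ce_{-5}(0)+Ce^{-cR^2}$, which implies \eqref{eq:tailup}.

\smallskip\noindent\textit{Step 2. Fast barriers, $j\ge2$ and $p=2$.}
Outside the low region, $\nu y^\sigma\ge e^{\theta\sigma}$, so that $\partial_s\phi\ge2e^{\theta\sigma}(r^{1-\sigma}\phi'-pr^{-\sigma}\phi)$. With \eqref{eq:low} this gives
\[
\int f\partial_s\phi\ge2e^{\theta\sigma}Z-C\varrho^{-\sigma}(Y+e^{-\theta k/2}).
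\]
Therefore $\dot Y\ge-C(\alpha+\varrho^{-\sigma})(Y+e^{-\theta k/2})$. If $\tau(R)\ge\eps t$, then $\int_0^t\varrho^{-\sigma}ds\le C$. Under \eqref{eq:cond} we thus obtain \eqref{eq:slow} with $e_{j-1}(t)$ in place of $e_{j-1}(0)$.

Apply this first with $j=2$ and $k=R^{1/12}$. Then apply it with $j=5$ and with $k$ given by \eqref{eq:k} for $E=e_1(t)$. We get $e_5(0)\le Ce_0(t)+Ce^{-cR^2}$, which implies \eqref{eq:taillow}.
\end{proof}

\subsection{Regularity estimates}\label{ssec:reg}
Let $\mu_T$ be the centred Maxwellian of mass one and temperature $T\in[1/2,1]$. The inequality below is an identity for smooth solutions. For weak solutions we prove it by mollification, following the commutator method of DiPerna and Lions \cite{DiL}. The commutator is not integrable in time by the usual estimates. We control it by using that only the set where the mollified solution is bounded matters.

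\begin{prop}\label{prop:renorm}
Let $g=f-\mu_T$. Let $S\in C^2(\R)$ be convex, with $S(0)=0$ and $S''$ compactly supported. Let $\varphi\ge0$ be smooth and compactly supported in $v$. Then for all $0\le t_1\le t_2$,
\begin{multline}\label{eq:renorm}
\Big[\int\varphi S(g)\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\varphi S''(g)\,(a*f)\nabla g\cdot\nabla g\\
\le\int_{t_1}^{t_2}\!\!\int\Big\{S(g)(\partial_t+\cG_f)\varphi+\varphi S'(g)Q(g,\mu_T)-\varphi\,(gS'(g)-S(g))\,\fc*f\Big\}.
\end{multline}
\end{prop}

\begin{proof}
Let $\eta$ be the multiple of $e^{-\la x\ra}$ with integral one. Then $|\nabla\eta|+|\nabla^2\eta|\le C\eta$ and $\eta(x+y)\le e^{|y|}\eta(x)$. For $\delta\in(0,1)$ set
\[
\eta_\delta=\delta^{-3}\eta(\cdot/\delta),\qquad f_\delta=\eta_\delta*f,\qquad g_\delta=f_\delta-\mu_T .
\]
For each $v$, the function $t\mapsto f_\delta(t,v)$ is absolutely continuous by \eqref{eq:weak} and \eqref{eq:quad}. Hence
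\begin{equation}\label{eq:moll}
\Big[\int\varphi S(g_\delta)\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big\{\int S(g_\delta)\partial_t\varphi+\la Q(f,f),\Psi_\delta\ra\Big\}dt,\qquad\Psi_\delta=\eta_\delta*(\varphi S'(g_\delta)).
\end{equation}
Let $B$ be a ball containing the support of $\varphi$. Choose $K_0$ such that $S'$ is constant on $[K_0-\sup\mu_T,\infty)$, and let $\Omega=\{v\in B:f_\delta(v)\le K_0\}$. Since $\eta$ decays exponentially, polynomial weights such as those in \eqref{eq:fisher}--\eqref{eq:abound} are harmless in convolutions evaluated on $B$.

In Steps 1 and 2 we show that, uniformly in $\delta$,
\begin{equation}\label{eq:dom}
\la Q(f,f),\Psi_\delta\ra\le C(1+D).
\end{equation}
To do so we split the kernel as $\chi_\delta(z)a(z)+(1-\chi_\delta(z))a(z)$.

\smallskip\noindent\textit{Step 1. Close collisions.}
Since $S'(g_\delta)$ is constant on $B\setminus\Omega$,
\[
\sup_{B(v,2\delta)}|\nabla^2\Psi_\delta|\le C+C\delta^{-2}\int_\Omega\eta_\delta(v-y)\,dy .
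\]
Let $n(v)=\int_{B(v,2\delta)}f$. For $y\in\Omega$ we have $n(v)\eta_\delta(v-y)\le e^2f_\delta(y)\le C$. Therefore
\[
n(v)^{1/2}\int_\Omega\eta_\delta(v-y)\,dy\le C\int\eta_\delta^{1/2}=C\delta^{3/2},
\]
and so $n(v)\sup_{B(v,2\delta)}|\nabla^2\Psi_\delta|^2\le C/\delta$. By Lemma~\ref{lem:diss}, the close collisions contribute at most $CD^{1/2}\delta^{(3-\sigma)/2}\le CD^{1/2}$.

\smallskip\noindent\textit{Step 2. The other collisions.}
Let $A^\delta=((1-\chi_\delta)a)*f$ and $B^\delta=\nabla\cdot A^\delta=((1-\chi_\delta)b)*f$. Put $J^\delta=A^\delta\nabla f-B^\delta f$. The remaining contribution is
\[
-\int(\eta_\delta*J^\delta)\cdot\big(S'(g_\delta)\nabla\varphi+\varphi S''(g_\delta)\nabla g_\delta\big).
\]
The part with $\nabla\varphi$ is at most $C(1+D)$, by \eqref{eq:fisher}--\eqref{eq:abound}. In the other part write $\eta_\delta*J^\delta=A^\delta\nabla f_\delta+\rho_\delta$. Since $A^\delta\ge0$, we have on $B$
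\[
-A^\delta\nabla f_\delta\cdot\nabla g_\delta\le\tfrac14A^\delta\nabla\mu_T\cdot\nabla\mu_T\le C(1+D)^{1/2}.
\]
It remains to bound $\int_\Omega|\rho_\delta||\nabla g_\delta|$.

Let $G=(\delta+|z|)^{1-\sigma}*f$. Then $|\nabla A^\delta|+|B^\delta|\le CG$ and $G(y)\le(1+|v-y|/\delta)^2G(v)$. Hence
\[
|\rho_\delta(v)|\le CG(v)\int\eta_\delta(v-y)\Big\la\frac{v-y}\delta\Big\ra^3\big(\delta|\nabla f|+f\big)(y)\,dy .
\]
Let $\hat\eta=\la x\ra^{18}\eta$. On $\Omega$, H\"older's inequality and the bound $f_\delta\le K_0$ give
\[
|\rho_\delta|\le CG\big\{\delta(\hat\eta_\delta*i)^{1/2}+(\hat\eta_\delta*f)^{1/6}\big\},\qquad|\nabla g_\delta|\le C\min\big\{\delta^{-1},(1+\hat\eta_\delta*i)^{1/2}\big\}.
\]
It follows that
\[
\int_\Omega|\rho_\delta||\nabla g_\delta|\le C\int_BG\,(1+\hat\eta_\delta*i)^{1/2}(1+\hat\eta_\delta*f)^{1/6}\le C\|G\|_{L^3(B)}(1+D)^{1/2}.
\]
Finally $(\delta+|z|)^{1-\sigma}\le|z|^{-2}\one_{|z|\le1}+C\la z\ra$. On a larger ball $B'$, the Hardy--Littlewood--Sobolev inequality, interpolation and \eqref{eq:hardy} yield
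\[
\|G\|_{L^3(B)}\le C(1+\|f\|_{L^{3/2}(B')})\le C(1+D)^{1/2}.
\]
This proves \eqref{eq:dom}.

\smallskip\noindent\textit{Step 3. The limit.}
Fix a time with $D<\infty$. Then $A=a*f$ and $b*f$ are locally bounded with polynomial growth. With $J=A\nabla f-(b*f)f$, the function $|J|^2/f$ is integrable against $\jv^{-7}$, and
\[
\la Q(f,f),\Psi_\delta\ra=-\int(\eta_\delta*J)\cdot\big(S'(g_\delta)\nabla\varphi+\varphi S''(g_\delta)\nabla g_\delta\big).
\]
On $\Omega$ we have $|\eta_\delta*J||\nabla g_\delta|\le C\{1+\eta_\delta*(|J|^2/f+i)\}$, and this majorant converges in $L^1(B)$. So, as $\delta\to0$,
\[
\la Q(f,f),\Psi_\delta\ra\to-\int J\cdot\nabla(\varphi S'(g)).
\]
Write $J=A\nabla g-(b*f)g+J^0$, where $\nabla\cdot J^0=Q(f,\mu_T)=Q(g,\mu_T)$. Integrate by parts, using $gS''(g)\nabla g=\nabla(gS'(g)-S(g))$. The limit equals
\[
\int\Big\{-\varphi S''(g)A\nabla g\cdot\nabla g+S(g)\cG_f\varphi+\varphi S'(g)Q(g,\mu_T)-\varphi(gS'(g)-S(g))\,\fc*f\Big\}.
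\]
By \eqref{eq:dom}, Fatou's lemma applies to the upper limit in \eqref{eq:moll}. This gives \eqref{eq:renorm}.
\end{proof}

We draw two consequences. The first is a family of Kato inequalities.

\begin{lem}\label{lem:kato}
Let $0\le s\le t$ and $g=f-\mu_T$. Let $\lambda>0$, with $\lambda\le1/100$ if $\sigma\ge2$. Then
\begin{gather}
\|g(t)\|_{L^1}\le\|g(s)\|_{L^1}+C\int_s^t\|g(t')\|_{L^1_{2-q}}dt',\label{eq:K0}\\
u(t)\le Cu(s)\qquad\text{if }t\le s+1,\label{eq:K1}\\
\int\jv^3h_-(t)\le C\Theta_\lambda(t-s)\,u(s)^{7/8}+C\int_s^t\Theta_\lambda(t-t')u(t')\,dt' .\label{eq:K2}
\end{gather}
\end{lem}

\begin{proof}
In \eqref{eq:renorm} take $S(x)=n^{-1}S_1(nx)$, where $S_1$ is convex, vanishes on $\R_+$ and has slope $-1$ near $-\infty$. Then $|S-x_-|+|xS'-S|\le C/n$. Letting $n\to\infty$,
\[
\Big[\int\varphi g_-\Big]_s^t\le\int_s^t\!\!\int\big\{g_-(\partial_t+\cG_{\mu_T}+\cG_g)\varphi+\varphi|Q(g,\mu_T)|\big\}.
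\]
Since $g_-\le C\mu$, this extends to all smooth $\varphi\ge0$ with $|\partial_t\varphi|+\sum_{j\le2}|\nabla^j\varphi|\le\Gamma(t')e^{r^2/20}$, where $\Gamma$ is bounded. For such $\varphi$, integrating first in $v$,
\[
\int g_-|\cG_g\varphi|+\int\varphi|Q(g,\mu_T)|\le C\Gamma\|g\|_{L^1_{2-q}}.
\]

The choice $\varphi=1$ gives \eqref{eq:K0}, because $\int g=0$. Now let $T=1$. The choice $\varphi=\jv^2$, with \eqref{eq:neg} and Gronwall's lemma, gives \eqref{eq:K1}. For \eqref{eq:K2} take $\varphi(t')=m_\lambda(t-t')$ and use Lemma~\ref{lem:super}. The initial term is handled by
\[
\int h_-e^{r^2/20}\le\|h\|_{L^1}^{7/8}\Big(\int\mu e^{2r^2/5}\Big)^{1/8}.\qedhere
\]
\end{proof}

The second consequence is a gradient estimate of Boccardo--Gallou\"et type \cite{BG}. It is linear in the size of $h$.

\begin{lem}\label{lem:BG}
For $t\ge1$ and $\varrho\ge1$, one has $\int_{t-1}^t\|\nabla h(s)\|_{L^1(B_\varrho)}ds\le C_\varrho\,u(t-1)$.
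\end{lem}

\begin{proof}
Let $U=u(t-1)$. By \eqref{eq:K1}, $u\le CU$ on $[t-1,t]$, so we may assume $U>0$. Use \eqref{eq:renorm} with $T=1$, $\varphi=\chi_\varrho$, $S'(0)=0$ and
\[
S''(x)=U^{-1}(1+|x|/U)^{-4/3}\quad\text{times a cut-off increasing to }1 .
\]
Then $|S'|\le3$ and $0\le xS'-S\le\frac32U^{1/3}|x|^{2/3}$. By \eqref{eq:hardy} and \eqref{eq:abound},
\[
\|\cG_f\varphi\|_\infty+\|\fc*f\|_{L^3(B_{2\varrho})}\le C_\varrho(1+D).
\]
So the initial term and the right-hand side of \eqref{eq:renorm} are at most $C_\varrho U$.

Let $F=(1+|h|/U)^{1/3}$. Removing the cut-off and using \eqref{eq:coer}, we get $\int_{t-1}^t\|\nabla F\|^2_{L^2(B_\varrho)}\le C_\varrho$. Also $\|F\|_{L^3(B_\varrho)}\le C_\varrho$. Since $|\nabla h|=3UF^2|\nabla F|$, we have on $B_\varrho$
\[
\|\nabla h\|_{L^1}\le3U\|F\|_{L^3}\|F\|_{L^6}\|\nabla F\|_{L^2}\le C_\varrho U(1+\|\nabla F\|_{L^2}^2).\qedhere
\]
\end{proof}

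We combine this lemma with the weak norm $[g]_\varrho=\sup_{\psi_0\in\mathcal S_\varrho}\int g\psi_0$. Mollification at scale $\eta\in(0,1)$ gives
\begin{equation}\label{eq:interp}
\|g\|_{L^1(B_\varrho)}\le\eta\|\nabla g\|_{L^1(B_{\varrho+1})}+C_{\varrho,\eta}[g]_{\varrho+1}.
\end{equation}

\section{Convergence to equilibrium}\label{sec:conv}

\subsection{Two preliminary bounds}
The first bound brings the solution close to equilibrium.

\begin{lem}\label{lem:enter}
For $R\ge1$, one has $\|h(t)\|_{L^1}\le C\big(R^{\sigma/2}D^{1/2}+R^{-1}+E_2(t,R)\big)$.
\end{lem}

\begin{proof}
We may assume that $E_2(t,R)$ is small. Let $g=\chi_R^2f$, and let $\mu^g$ be the Maxwellian with the same mass, momentum and energy. Then $H(g)\le C$ and
\[
\|f-g\|_{L^1}+\|\mu^g-\mu\|_{L^1}\le CE_2(t,R).
\]
Let $D_0$ be the entropy dissipation for $\gamma=0$. Since $|z|\le4R$ on the support of $gg_*$,
\[
D_0(g)\le CR^\sigma D+C\int_{r>R}f\le CR^\sigma D+CR^{-2}.
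\]
By the theorem of Desvillettes and Villani \cite{DV2}, $D_0(g)\ge c\int g\log(g/\mu^g)$, where $c$ depends only on the mass, the temperature and an upper bound for the entropy of $g$. The Csisz\'ar--Kullback--Pinsker inequality concludes the proof.
\end{proof}

The second bound is Duhamel's formula in dual form.

\begin{lem}\label{lem:duhamel}
Let $R=R(s)\ge1$ be $C^1$, with $0\le\dot R\le C$. Let $0<\lambda_*\le\lambda_1$ and $\Theta_*=\Theta_{\lambda_*}$. For $0\le t_1\le t$, put $L_1=27L$ and
\[
P(s)=\Theta_*(t-s-L_1R(s)^\sigma),\qquad n(s)=R^{-\sigma}+\dot R/R .
\]
Then for $\psi_0\in\mathcal S_\varrho$,
\begin{multline*}
\Big|\int h(t)\chi_{R(t)}(\psi_0-\pi\psi_0)\Big|\le C_\varrho\Big\{u(t_1)P(t_1)+\int_{t_1}^tP\,n\Big(\int_{R<r<2R}r^2f\Big)ds\\
+\int_{t_1}^t\Theta_*(t-s)R^{-\sigma}E_2(s,R)\,ds+\int_{t_1}^tP\big(e^{-R^2/20}+R^4(1+D)^{1/2}u^{3/2}\big)ds\Big\}.
\end{multline*}
\end{lem}

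\begin{proof}
Let $\varphi(s)=\chi_{R(s)}\psi(t-s)$, with $\psi$ from Proposition~\ref{prop:dual}. By \eqref{eq:weak},
\[
\Big[\int h\varphi\Big]_{t_1}^t=\int_{t_1}^t\Big\{\int h\,(\partial_s+\cL^*)\varphi+\frac12\iint hh_*\cK\varphi\Big\}ds .
\]
We have $|\varphi|\le C_\varrho\jv^2P$ and $|\nabla^2\varphi|\le C_\varrho R^4P$. Together with \eqref{eq:quad}, these bound the initial term and the quadratic term. Moreover
\[
(\partial_s+\cL^*)\varphi=\big\{\psi(\partial_s+\cG)\chi_R+2\ell_1\nabla\chi_R\cdot\nabla\psi\big\}+(1-\chi_R)\cN\psi-\cN((1-\chi_R)\psi).
\]
By \eqref{eq:ell}, \eqref{eq:Grad} and Proposition~\ref{prop:dual}, the braces are bounded by $C_\varrho\,nPr^2\one_{R\le r\le2R}$. By \eqref{eq:N}, the last two terms are bounded by
\[
C_\varrho\big(R^{-\sigma}\one_{r\ge R}+e^{-R^2/20}\big)\jv^2\Theta_*(t-s).
\]
It remains to use $|h|\le f+\mu$.
\end{proof}

\subsection{The upper bound}

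\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
It suffices to prove the bound with $(1+\eps)^2$ in place of $1+\eps$. By \eqref{eq:tailup} there is $c_1\in(0,1/20]$ such that
\begin{equation}\label{eq:tail1}
E_2(s,R)\le C\cT(s/(1+\eps))+Ce^{-c_1R^2}.
\end{equation}
If $\sigma<2$, let $\lambda=\lambda_*=\lambda_0$. If $\sigma\ge2$, let $\lambda_*=2\lambda\le\min(\lambda_1,1/100)$, where $\lambda$ will be taken small in Step 2. Write $\Theta=\Theta_\lambda$ and
\[
\cR_0(t)=\frac14\int\jv^2f_0\,\Theta\big(t-(1+\eps)^2\tau(v)\big)\,dv .
\]
This function is continuous and decreases from $1$ to $0$. Also $\cT(t/(1+\eps))\le4\cR_0(t)$. We must show that $u\le C\cR_0$.

\smallskip\noindent\textit{Step 1. The comparison function.}
Let $\delta\in(0,1/2)$, to be chosen at the end. Let $t_0$ satisfy $\cR_0(t_0)=\delta'$, where $\delta'\le\delta$. Any interval of length $T$ contains a time with $D\le C/T$. Apply Lemma~\ref{lem:enter}, \eqref{eq:tail1} and \eqref{eq:neg}, choosing $R$ large, then $\delta'$ small and $T$ large, in terms of $\delta$. We find $t_1\in[t_0,t_0+T]$ with $u(t_1)\le\delta$. Put
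\[
\cR(t)=(1-\delta)\cR_0(t)+\delta\,\Theta(t-t_1).
\]
Then $u(t_1)\le\delta\le\cR(t_1)\le2\delta$. Until $\delta$ is chosen, constants are independent of $\delta$ and $t_1$.

The function $\cR$ has the form $\int\Theta(t-x)\,d\nu(x)$, where $\nu$ is a probability measure on $[0,\infty)$. Hence $\cR(0)=1$ and
\begin{equation}\label{eq:R1}
\Theta(t-s)\cR(s)\le\cR(t)\le\cR(s),\qquad0\le s\le t .
\end{equation}
We claim that
\begin{equation}\label{eq:R2}
\int_0^t\Theta_*(t-s)\,\cR(s)^{9/8}(1+D)\,ds\le C\cR(t).
\end{equation}
The part containing $D$ follows from \eqref{eq:R1} and $\int D\le C$. If $\sigma\ge2$, the other part also follows from \eqref{eq:R1}, because $\Theta_*=\Theta^2$. If $\sigma<2$, then $\dot\cR+\lambda\cR=\lambda\nu((t,\infty))\ge0$ almost everywhere. So $y=\cR^{9/8}$ satisfies
\[
\dot y+\lambda y+\tfrac\lambda8y=\tfrac98\cR^{1/8}(\dot\cR+\lambda\cR)\le\tfrac98(\dot\cR+\lambda\cR).
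\]
Multiplying by $e^{-\lambda(t-s)}$ and integrating gives \eqref{eq:R2}.

\smallskip\noindent\textit{Step 2. The cut-off radius.}
Define
\[
R(s)^2=1+\frac2{c_1}\int_s^{s+1}\log\frac1{\cR(s')}\,ds' .
\]
By \eqref{eq:R1}, we have $0\le\dot R\le C$ and
\[
c\cR^2\le e^{-c_1R^2}\le\cR^2,\qquad R(t)^2-R(s)^2\le\frac{2\lambda}{c_1}(t-s)^\beta,\qquad R(s)^2\le1+\frac{2\lambda}{c_1}(s+1)^\beta .
\]
It follows that
\begin{equation}\label{eq:R3}
L_1R(s)^\sigma\le\eps s+C,\qquad R^4P(s)\le R^4e^{\lambda_*L_1^\beta R^q}\Theta_*(t-s)\le C\cR(s)^{-1/8}\Theta_*(t-s).
\end{equation}
Indeed, \eqref{eq:R3} is automatic if $\sigma<2$. If $\sigma\ge2$, it holds once $\lambda$ is small in terms of $\eps$, $c_1$ and $L_1$. We fix $\lambda$ accordingly.

We next show that
\begin{equation}\label{eq:R4}
\int_0^tP(s)n(s)\,\cT(s/(1+\eps))\,ds\le C\cR_0(t).
\end{equation}
By Fubini's theorem it suffices to prove
\[
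I(v):=\int_0^{\min(t,(1+\eps)\tau(v))}Pn\,ds\le C\,\Theta\big(t-(1+\eps)^2\tau(v)\big).
\]
Suppose first that $x=t-(1+\eps)^2\tau(v)\ge0$. By \eqref{eq:R3}, $Pn\le C\Theta_*(t-(1+\eps)s)$. Hence $I(v)\le C\int_x^\infty\Theta_*\le C\Theta(x)$.

If $x<0$, we need $\int_0^tPn\,ds\le C$. Let $s_0\geq0$ be the first time with $t-s_0\le2L_1R(s_0)^\sigma$. For $s<s_0$ we have $Pn\le C\Theta_*((t-s)/2)$, which is integrable. On the remaining interval,
\[
\int_{s_0}^tn\,ds\le2L_1+\log\frac{R(t)}{R(s_0)}\le C,
\]
because $R(t)^2\le R(s_0)^2+CR(s_0)^q$. This proves \eqref{eq:R4}.

\smallskip\noindent\textit{Step 3. The weak norm.}
For $t\ge t_1$ let $M(t)=\sup_{[t_1,t]}u/\cR$. We estimate the terms in Lemma~\ref{lem:duhamel}.
\begin{itemize}
\item By \eqref{eq:R3} and \eqref{eq:R1}, $u(t_1)P(t_1)\le C\delta^{-1/8}\cR(t)$.
\item By \eqref{eq:tail1} and \eqref{eq:R2}--\eqref{eq:R4}, the two tail terms and the term with $e^{-R^2/20}$ are at most $C\cR(t)$.
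\item For $s\in[t_1,t]$ we have $u^{3/2}\cR^{-1/8}\le C\delta^{1/4}M(t)^{3/2}\cR^{9/8}$. By \eqref{eq:R3} and \eqref{eq:R2}, the last term is at most $C\delta^{1/4}M(t)^{3/2}\cR(t)$.
\end{itemize}
Now $\int h\,\pi\psi_0=0$, and $\int_{r>R(t)}r^2|h(t)|\le C\cR(t)$ by \eqref{eq:tail1}. Therefore
\begin{equation}\label{eq:weaknorm}
[h(t)]_\varrho\le C_\varrho\big(\delta^{-1/8}+\delta^{1/4}M(t)^{3/2}\big)\cR(t),\qquad t\ge t_1 .
\end{equation}

\smallskip\noindent\textit{Step 4. The strong norm.}
Use \eqref{eq:K2} with $2\lambda$ in place of $\lambda$, together with \eqref{eq:R1}. This gives
\[
\int\jv^3h_-(s)\le C\big(\delta^{-1/8}+M(s)\big)\cR(s),\qquad s\ge t_1 .
\]
For $t\ge t_1+1$, \eqref{eq:K1} and \eqref{eq:neg} give
\[
u(t)\le C\int_{t-1}^tu(s)\,ds\le C\int_{t-1}^t\Big\{\frac1\varrho\int\jv^3h_-+\varrho^2\|h\|_{L^1(B_\varrho)}\Big\}ds .
\]
Apply \eqref{eq:interp}, Lemma~\ref{lem:BG} and \eqref{eq:weaknorm}. We obtain
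\[
\frac{u(t)}{\cR(t)}\le\Big(\frac C\varrho+C_\varrho\eta\Big)M(t)+C_{\varrho,\eta}\big(\delta^{-1/8}+\delta^{1/4}M(t)^{3/2}\big).
\]
On $[t_1,t_1+1]$ we have $u/\cR\le C$ by \eqref{eq:K1}. Choose $\varrho$ large and then $\eta$ small. There are then constants $C_2,C_3\ge1$ such that, for $t\ge t_1$,
\[
M(t)\le C_2\big(\delta^{-1/8}+\delta^{1/4}M(t)^{3/2}\big),\qquad M(t+1)\le C_3M(t).
\]
The second inequality comes from \eqref{eq:K1} and \eqref{eq:R1}.

Fix $\delta$ with $(2C_2C_3)^{3/2}\delta^{1/16}\le1$. If $M(t)\le2C_2\delta^{-1/8}$, the second inequality gives $\delta^{1/4}M(t+1)^{3/2}\le1$. The first then gives $M(t+1)\le2C_2\delta^{-1/8}$. Since $M(t_1)\le1$, induction shows that $u\le C\cR$ on $[t_1,\infty)$.

Finally $\cR_0(t_1)\ge\delta'\Theta(T)=:c$. Hence $\cR_0(t)\ge c\,\Theta(t-t_1)$ for all $t\ge0$. This gives $\cR\le C\cR_0$ on $[t_1,\infty)$, and $u\le8\le C\cR_0$ on $[0,t_1]$.
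\end{proof}

\subsection{The lower bound and the optimal rates}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
For $t>0$ apply \eqref{eq:taillow} with $\tau(R)=\eps t$. Since $u(t)\ge E_2(t,R)-Ce^{-R^2/4}$, we get
\[
\cT((1+\eps)^2t)\le Cu(t)+Ce^{-ct^{2/\sigma}}.
\]
As $\eps$ is arbitrary, this is the required bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rates}]
Split the integral in \eqref{eq:main} according to the size of $\tau(v)$. For every $\eps\in(0,1)$ we obtain constants $C,c>0$ such that, for $t\ge1$,
\begin{equation}\label{eq:two}
c\,\cT((1+\eps)t)-Ce^{-ct^{2/\sigma}}\le u(t)\le C\,\cT((1-\eps)t)+Ce^{-ct^\beta}.
\end{equation}
Now $\cT(t)\to0$, and $f_0$ can be chosen so that this convergence is as slow as we like. Also
\[
\kappa_s=\liminf_{t\to\infty}\,(2\sigma t)^{-s/\sigma}\log(1/\cT(t)).
\]
These facts and \eqref{eq:two} give (i), (ii), (iii) and the equivalence in (v).

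For (iv), let $0<\lambda'\le\lambda_0$. Then $\Theta_{\lambda_0}(x)\le e^{-\lambda'x}$ for all real $x$, so
\[
u(t)\le Ce^{-\lambda't}\int\jv^2f_0\,e^{\lambda'(1+\eps)\tau(v)}.
\]
The integral is finite for small $\eps$ if $\lambda'<2\sigma\kappa_\sigma$. The opposite bound on the lower limit follows from \eqref{eq:two}, since $2/\sigma>1$.

It remains to treat compactly supported data in (v). For large $\varrho$, \eqref{eq:tailup} gives $E_2(s,\varrho/2)\le Ce^{-c\varrho^2}$ for all $s\geq0$. Use Lemma~\ref{lem:logistic} with $p=2$, $\theta=1/10$, $k=40\varrho^2$ and $\varrho$ independent of time. By \eqref{eq:phider} and \eqref{eq:low}, $Z\le Ck\varrho^{-\sigma}(Y+e^{-\theta k})$. Hence
\[
\dot Y\le C_1(\varrho^{2-\sigma}+D)(Y+e^{-2\varrho^2}),\qquad Y(0)\le3e^{-4\varrho^2}.
\]
For large $t$ choose $\varrho^\sigma=C_1t$. Then $E_2(t,\varrho)\le2Y(t)\le Ce^{-\varrho^2}$, and so
\[
\|h(t)\|_{L^1}\ge\int_{r>\varrho}\mu-Ce^{-\varrho^2}\ge e^{-\varrho^2/2}.\qedhere
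\]
\end{proof}

\subsection{The asymptotic profile}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Constants may now depend on $f_0$. We have $2^{-2/\sigma}\cT(2t)\le\cE(t)\le\cT(t)$. The doubling assumption thus gives $\cE\asymp\cT$, and $\cT(t)\ge ct^{-N_0}$ for some $N_0$ and all $t\geq1$. By \eqref{eq:two}, $u\le C\cT$.

Let $t$ be large, and write
\[
\cE=\cE(t),\qquad X=t^{1/\sigma},\qquad R=\cE^{-\kappa},\qquad0<\kappa<\min\Big(\frac1{14},\frac1{\sigma N_0}\Big).
\]
Then $R\to\infty$ and $R=o(X)$. All estimates below are uniform in $t'\in[t-1,t]$.

\smallskip\noindent\textit{Step 1. The energy in the tail.}
For $s\in[t/2,t]$, \eqref{eq:tailup} gives $E_{3/2}(s,\rho)\le CX^{-1/2}\cE+Ce^{-c\rho^2}$. Integrating by parts in $\rho$, we get for $R'\ge R$
\begin{equation}\label{eq:mid}
\int_{R<r<R'}r^2f(s)\le C(R'/X)^{1/2}\cE+Ce^{-cR^2}.
\end{equation}

Fix $\eta\in(0,1)$. Let $\phi_0=r^2(1-\chi_{\eta X})$, viewed as a function of $r$, and for $s\in[0,t']$ put
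\[
\phi(s,v)=\phi_0\big((r^\sigma-2\sigma(t'-s))_+^{1/\sigma}\big).
\]
Then $\partial_s\phi=2r^{1-\sigma}\phi'$. Moreover $\phi$ vanishes for $r\le\eta X$, and $|\nabla^2\phi|\le C_\eta$. By \eqref{eq:tailup} and doubling, $E_2(s,\eta X/2)\le C_\eta\cE$ for all $s\ge0$. Lemma~\ref{lem:radial} with $\theta=\delta=1/10$ therefore yields
\[
\Big|\int f(t')\phi_0-\int f_0\phi(0)\Big|\le C_\eta\cE\int_0^{t'}\big(X^{-1-\sigma}+X^{-2}D^{1/2}\big)ds\le C_\eta X^{-1/2}\cE .
\]
Next,
\[
\Big|\int f_0\phi(0)-\cE(t')\Big|\le(2\eta X)^2\int_{\tau(v)>t'}f_0\le C\eta^2\cE .
\]
Also $\cE(t')-\cE(t)=o(\cT(t-1))=o(\cE)$, by the uniform continuity of $x\mapsto(1-x)_+^{2/\sigma}$ on $\R_+$. Use \eqref{eq:mid} with $R'=2\eta X$, and let $\eta\to0$ after $t\to\infty$. We conclude that
\begin{equation}\label{eq:tailenergy}
\int(1-\chi_R)\,r^2h(t')=\cE+o(\cE).
\end{equation}

\smallskip\noindent\textit{Step 2. Weak convergence.}
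Apply Lemma~\ref{lem:duhamel} on $[t/2,t']$, with the constant radius $R$ and with $\lambda_*=\lambda_1$. There $\int P(1+D)\,ds\le CR^\sigma$. By \eqref{eq:mid} with $R'=2R$, and since $u\le C\cE$ and $E_2(s,R)\le C\cE$ on this interval,
\[
\Big|\int h(t')\chi_R(\psi_0-\pi\psi_0)\Big|\le C_\varrho\Big\{\Theta_{\lambda_1}(t/4)+\big((R/X)^{1/2}+R^{-\sigma}\big)\cE+e^{-cR^2}+R^7\cE^{3/2}\Big\}=o(\cE).
\]
The coefficient of $r^2$ in $\pi\psi_0$ is $\frac16\int\psi_0(r^2-3)\mu$. The terms of lower degree contribute $O(\cE/R)$ outside $B_R$. With \eqref{eq:tailenergy} we find
\[
\int h(t')\psi_0=-\int h(t')(1-\chi_R)\pi\psi_0+o(\cE)=-\frac\cE6\int\psi_0(r^2-3)\mu+o(\cE),
\]
uniformly in $\psi_0\in\mathcal S_\varrho$.

Let $T=1-\cE/3$ and $g=f-\mu_T$. In $L^1$ we have
\begin{equation}\label{eq:muT}
\mu_T-\mu=-\frac\cE6(r^2-3)\mu+O(\cE^2).
\end{equation}
Hence $[g(t')]_\varrho=o(\cE)$ for each $\varrho$.

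\smallskip\noindent\textit{Step 3. Strong convergence.}
We have $\|g(t')\|_{L^1_2}\le C\cE$. Lemma~\ref{lem:BG} gives $\int_{t-1}^t\|\nabla g\|_{L^1(B_\varrho)}\le C_\varrho\cE$. By \eqref{eq:interp},
\[
\int_{t-1}^t\|g\|_{L^1_{2-q}}\,dt'\le(C\varrho^{-q}+C_\varrho\eta)\cE+o(\cE)
\]
for all fixed $\varrho$ and $\eta$. So the left-hand side is $o(\cE)$. Averaging \eqref{eq:K0} over $s\in[t-1,t]$ gives $\|g(t)\|_{L^1}=o(\cE)$. The theorem follows from \eqref{eq:muT} and from $\frac16\int|r^2-3|\,\mu=\sqrt{6/(\pi e^3)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALL} R.~Alexandre, J.~Liao and C.~Lin. Some a priori estimates for the homogeneous Landau equation with soft potentials. \emph{Kinet. Relat. Models} 8 (2015).

\bibitem{BG} L.~Boccardo and T.~Gallou\"et. Non-linear elliptic and parabolic equations involving measure data. \emph{J. Funct. Anal.} 87 (1989).

\bibitem{CSS} S.~Cameron, L.~Silvestre and S.~Snelson. Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

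\bibitem{CCL} E.~A.~Carlen, M.~C.~Carvalho and X.~Lu. On strong convergence to equilibrium for the Boltzmann equation with soft potentials. \emph{J. Stat. Phys.} 135 (2009). arXiv:0808.1064.

\bibitem{C} K.~Carrapatoso. On the rate of convergence to equilibrium for the homogeneous Landau equation with soft potentials. \emph{J. Math. Pures Appl.} 104 (2015). arXiv:1405.0171.

\bibitem{CDH} K.~Carrapatoso, L.~Desvillettes and L.~He. Estimates for the large time behavior of the Landau equation in the Coulomb case. \emph{Arch. Ration. Mech. Anal.} 224 (2017). arXiv:1510.08704.

\bibitem{CM} K.~Carrapatoso and S.~Mischler. Landau equation for very soft and Coulomb potentials near Maxwellians. \emph{Ann. PDE} 3 (2017). arXiv:1512.01638.

\bibitem{CTW} K.~Carrapatoso, I.~Tristani and K.-C.~Wu. Cauchy problem and exponential stability for the inhomogeneous Landau equation. \emph{Arch. Ration. Mech. Anal.} 221 (2016).

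\bibitem{DL} P.~Degond and M.~Lemou. Dispersion relations for the linearized Fokker--Planck equation. \emph{Arch. Ration. Mech. Anal.} 138 (1997).

\bibitem{D} L.~Desvillettes. Entropy dissipation estimates for the Landau equation in the Coulomb case and applications. \emph{J. Funct. Anal.} 269 (2015). arXiv:1408.6025.

\bibitem{DGGL} L.~Desvillettes, W.~Golding, M.~P.~Gualdani and A.~Loher. Production of the Fisher information for the Landau--Coulomb equation with $L^1$ initial data. arXiv:2410.10765.

\bibitem{DV1} L.~Desvillettes and C.~Villani. On the spatially homogeneous Landau equation for hard potentials. I. \emph{Comm. Partial Differential Equations} 25 (2000), 179--259.

\bibitem{DV2} L.~Desvillettes and C.~Villani. On the spatially homogeneous Landau equation for hard potentials. II. \emph{Comm. Partial Differential Equations} 25 (2000), 261--298.

\bibitem{DiL} R.~J.~DiPerna and P.-L.~Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98 (1989).

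\bibitem{GS} N.~Guillen and L.~Silvestre. The Landau equation does not blow up. \emph{Acta Math.} 234 (2025).

\bibitem{Guo} Y.~Guo. The Landau equation in a periodic box. \emph{Comm. Math. Phys.} 231 (2002).

\bibitem{Ji} S.~Ji. Dissipation estimates of the Fisher information for the Landau equation. arXiv:2410.09035.

\bibitem{Li} X.~Li. Leafwise thermalization for the cut-off Boltzmann equation and convergence to equilibrium for large homogeneous data. arXiv:2612.49026.

\bibitem{Lie} G.~M.~Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.

\bibitem{Mo} C.~Mouhot. Rate of convergence to equilibrium for the spatially homogeneous Boltzmann equation with hard potentials. \emph{Comm. Math. Phys.} 261 (2006).

\bibitem{MS} C.~Mouhot and R.~M.~Strain. Spectral gap and coercivity estimates for linearized Boltzmann collision operators without angular cutoff. \emph{J. Math. Pures Appl.} 87 (2007).

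\bibitem{Si} L.~Silvestre. Upper bounds for parabolic equations and the Landau equation. \emph{J. Differential Equations} 262 (2017).

\bibitem{SG} R.~M.~Strain and Y.~Guo. Exponential decay for soft potentials near Maxwellian. \emph{Arch. Ration. Mech. Anal.} 187 (2008).

\bibitem{TV} G.~Toscani and C.~Villani. On the trend to equilibrium for some dissipative systems with slowly increasing a priori bounds. \emph{J. Stat. Phys.} 98 (2000).

\bibitem{V98} C.~Villani. On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations. \emph{Arch. Ration. Mech. Anal.} 143 (1998).

\bibitem{V25} C.~Villani. Fisher information in kinetic theory. arXiv:2501.00925.

\end{thebibliography}
\end{document}
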